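\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Nbar}{\overline{\mathbb{N}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cu}{\operatorname{Cu}}
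\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[AF-Embeddings, Crossed Products, and the UCT]{AF-Embeddings, Crossed Products, \\ and the Universal Coefficient Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The AF-embedding conjecture, which goes back to Blackadar and Kirchberg, predicts that every separable, nuclear, stably finite $C^*$-algebra embeds into an AF-algebra. We prove that it is equivalent to the validity, for all separable nuclear $C^*$-algebras, of the universal coefficient theorem with two specific coefficient algebras. These are the universal UHF algebra and the multiplier algebra of one of its hereditary subalgebras. The conjecture is also equivalent to its restriction to Cuntz--Pimsner algebras, or just crossed products by $\Z$, over nuclear AF-embeddable algebras, and to its restriction to algebras with a single non-trivial ideal.
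\end{abstract}

\maketitle

\section{Introduction}

Subalgebras of AF-algebras are quasidiagonal, and quasidiagonal $C^*$-algebras are stably finite. Blackadar and Kirchberg asked in \cite{BK} whether both implications can be reversed for separable nuclear $C^*$-algebras. By the \emph{AF-embedding conjecture} we mean the assertion that they can: every separable, nuclear, stably finite $C^*$-algebra is AF-embeddable. See \cite{SchSurvey} for a recent survey.

The conjecture was verified for $C(X) \rtimes \Z$ by Pimsner \cite{Pimsner}, for crossed products of AF-algebras by $\Z$ by N.~Brown \cite{BrownAFE}, and for Cuntz--Pimsner algebras over AF-algebras by Schafhauser \cite[Theorem C]{SchCP}. Ozawa proved it for cones \cite{Ozawa}, and Gabe for traceless algebras \cite{GabeAF}. In the presence of a faithful trace, the main results are the quasidiagonality theorem of Tikuisis, White, and Winter \cite{TWW} and the embedding theorem of Schafhauser \cite{SchAF}. Both assume the universal coefficient theorem (UCT) of \cite{RS}, which also underlies the results on extensions in \cite{Spielberg, BD}. Whether every separable nuclear $C^*$-algebra satisfies the UCT is a central open problem, and it is natural to ask whether its role in these theorems is essential (see \cite{Winter}). Lin has recently announced a proof of quasidiagonality in the unital simple case which avoids the UCT \cite{LinETR}; we will not use this.

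We determine exactly how much of the UCT the AF-embedding conjecture requires. Let $\cQ$ be the universal UHF algebra, and let $\cQ_0$ be a non-unital hereditary subalgebra of $\cQ$ on which the trace has norm one. Then $K_0(\cQ) = \Q$ and $K_0(M(\cQ_0)) = \R$.

\begin{theoremA}
The following are equivalent:
\begin{enumerate}
\item every separable, nuclear, stably finite $C^*$-algebra is AF-embeddable;
\item for every separable nuclear $C^*$-algebra $A$, the natural maps
\[ KK(A, \cQ) \to \Hom(K_0(A), \Q), \qquad KK(A, M(\cQ_0)) \to \Hom(K_0(A), \R) \]
are isomorphisms.
\end{enumerate}
\end{theoremA}

We do not decide whether these two statements are true. The theorem shows that a proof of the conjecture would also prove the UCT in rational $K$-homology for all separable nuclear algebras, including the purely infinite ones. Conversely, the conjecture has no obstruction beyond these two $KK$-groups.

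To prove that (2) implies (1), we place an algebra with a faithful trace inside $M(\cQ_0)$ and use the classification of maps into the corona algebra to enlarge it to an algebra satisfying the UCT. For a general stably finite algebra we work with one finite set at a time and descend through the ideal lattice. At each stage we either find a suitable trace or can pass to a nearby smaller ideal. The key point is that the second kind of step does not spoil the approximation already achieved.

The proof that (1) implies (2) uses only special algebras. In particular, extending the theorems of Brown and Schafhauser from AF coefficients to nuclear AF-embeddable coefficients is as hard as the whole conjecture.

\begin{theoremB}
Each of the following is equivalent to the AF-embedding conjecture:
\begin{enumerate}
\item if $A$ is nuclear and AF-embeddable, $H$ is a separable $C^*$-correspondence over $A$, and $\cO_A(H)$ is stably finite, then $\cO_A(H)$ is AF-embeddable;
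\item if $A$ is nuclear and AF-embeddable, $\alpha \in \operatorname{Aut}(A)$, and $A \rtimes_\alpha \Z$ is stably finite, then $A \rtimes_\alpha \Z$ is AF-embeddable;
\item every separable, nuclear, stably finite $C^*$-algebra with exactly one non-trivial ideal is AF-embeddable.
\end{enumerate}
\end{theoremB}

Through Theorem A, the conjecture has consequences for algebras which need not be finite.

\begin{theoremC}
Suppose the AF-embedding conjecture holds, and let $A$ be a separable nuclear $C^*$-algebra.
\begin{enumerate}
\item If $A$ is unital and $[1] \in K_0(A)$ has infinite order, then $A$ embeds unitally into $\cO_\infty \otimes \cQ$.
\item The product $K_*(A) \otimes K_*(B) \otimes \Q \to K_*(A \otimes B) \otimes \Q$ is injective for every separable $C^*$-algebra $B$.
\item If $A$ is strongly self-absorbing, then $A \otimes \cQ$ is $\cQ$, $\cO_\infty \otimes \cQ$, or $\cO_2$.
\end{enumerate}
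\end{theoremC}

Section \ref{sec:KK} collects the required facts about extensions and $KK$-theory. Section \ref{sec:traces} studies maps into $M(\cQ_0)$ and treats algebras with a faithful trace. The general embedding theorem is proved in Section \ref{sec:embedding}. In Section \ref{sec:necessity} we construct the crossed products and extensions which complete the proofs of Theorems A and B, and Theorem C is deduced in Section \ref{sec:applications}.

\begin{notation}
By convention, AF-algebras are separable and ideals are closed. We write $A^+$ for $A$ with a new unit adjoined, $SA$ for the suspension, $\K$ for the compact operators, and $\Nbar = \mathbb{N} \cup \{\infty\}$. An algebra $A$ is \emph{stably finite} if every isometry in each $M_n(A^+)$ is unitary. Kasparov products are written as compositions.
\end{notation}

\section{Extensions and Kasparov Theory}\label{sec:KK}

Our general reference for this section is \cite{Blackadar}. Suppose $I$ and $B$ are separable and $B$ is nuclear. An extension
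\[ 0 \longrightarrow I \overset{j}{\longrightarrow} E \longrightarrow B \longrightarrow 0 \]
has a class $\delta \in KK^1(B, I)$. This class gives the boundary maps in the six-term sequences, and $[j] \circ \delta = 0$. If $I$ is stable and non-zero, every class arises from an essential extension. For a separable nuclear first variable, there is a six-term sequence in the second variable for any extension of $\sigma$-unital algebras \cite{Skandalis}.

An algebra $E$ is stably finite exactly when no non-zero projection in $E \otimes \K$ has class zero in $K_0(E)$. This gives the following observation from \cite{Spielberg}.

\begin{lemma}\label{lem:finite}
If $I$ and $E/I$ are stably finite and $K_0(I) \to K_0(E)$ is injective, then $E$ is stably finite.
\end{lemma}

\begin{proof}
A projection with class zero in $K_0(E)$ vanishes in the quotient. It therefore lies in $I \otimes \K$ and has class zero in $K_0(I)$.
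\end{proof}

Call a $C^*$-algebra $N$ \emph{acyclic} if it is separable and nuclear and $K_*(N) = 0$. For a $\sigma$-unital algebra $B$, let $\mathrm{U}(B)$ denote the statement
\[ KK(N, B) = 0 \quad \text{for every acyclic } N. \]
By suspension, $\mathrm{U}(B)$ is equivalent to the same statement for $KK^1$. Let
\[ \gamma_{A,B} : KK(A, B) \to \Hom(K_*(A), K_*(B)) \]
be the natural map. The next lemma is standard (compare \cite{Skandalis}).

\begin{lemma}\label{lem:acyclic}
Suppose $K_*(B)$ is divisible. Then $\mathrm{U}(B)$ holds if and only if $\gamma_{A,B}$ is bijective for every separable nuclear $A$.
\end{lemma}

\begin{proof}
Assume $\mathrm{U}(B)$. By \cite{RS}, there are a separable commutative algebra $A_0$ and $\kappa \in KK(A_0, A)$ inducing an isomorphism on $K$-theory. Realize $\kappa \in KK^1(SA_0, A \otimes \K)$ by an extension. Its middle term is acyclic, so $\kappa$ induces an isomorphism $KK(A, B) \to KK(A_0, B)$. Since $\gamma_{A_0, B}$ is bijective by the UCT, so is $\gamma_{A,B}$. The converse is immediate.
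\end{proof}

For separable $A$ and $B$, the group $KK(A,B)$ has a group topology given by a complete separable pseudometric. In this topology $x_n \to x_\infty$ if and only if some element of $KK(A, C(\Nbar) \otimes B)$ takes the value $x_n$ at each $n \in \Nbar$ \cite{DadTop}.

\begin{proposition}\label{prop:rational}
If $\mathrm{U}(\cQ)$ holds, then $\mathrm{U}(B)$ holds for every separable $B$ which satisfies the UCT and whose $K$-groups are rational vector spaces.
\end{proposition}

\begin{proof}
Put $I = c_0 \otimes \cQ \otimes \K$. Each such $B$ is a $KK$-retract of $I \oplus SI$, so it suffices to prove $\mathrm{U}(I)$. Let $N$ be acyclic, and realize $\delta \in KK^1(N, I)$ by an extension with inclusion $j : I \to E$. Then $j$ identifies $K_0(E)$ with $\bigoplus_n \Q$.

By Lemma \ref{lem:acyclic}, $\gamma_{E,\cQ}$ is a bijection onto $\Hom(K_0(E), \Q)$. It is continuous for the topology of pointwise convergence, with $\Q$ discrete. Hence $KK(E, \cQ)$ is Hausdorff, and $\gamma_{E,\cQ}$ is a homeomorphism by the open mapping theorem for Polish groups. The classes $r_n \in KK(E, \cQ)$ inducing the coordinate functionals therefore tend to zero. By the description of convergence and split exactness, there is $r \in KK(E, I)$ with coordinates $r_n$. The UCT for $I$ gives $r \circ [j] = [\id_I]$. Thus $\delta = r \circ [j] \circ \delta = 0$.
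\end{proof}

A representation $\theta$ of $B$ on a separable Hilbert space $\cH$ will be called \emph{ample} if its unital extension to $B^+$ is injective modulo $\K(\cH)$. Ampleness passes to restrictions to subalgebras. For any $D$, we identify $\theta$ with $1 \otimes \theta : B \to M(D \otimes \K(\cH))$.

Part (1) below is Voiculescu's theorem, and (2) and (3) are standard consequences of Kasparov's absorption theorem \cite[Theorem 6]{Kasparov}. Part (4) is the stable uniqueness theorem of Dadarlat and Eilers \cite[Section 3]{DE}. See also \cite[Section 2]{SchAF}.

\begin{theorem}\label{thm:absorption}
Suppose $B$ and $D$ are separable, $B$ is nuclear, and $\theta$ is an ample representation of $B$.
\begin{enumerate}
\item Any two ample representations of $B$ are approximately unitarily equivalent.
\item If a Busby map $\beta : B \to M(D \otimes \K)/(D \otimes \K)$ has class zero in $KK^1(B, D)$, then the Busby maps $\beta \oplus \theta$ and $0 \oplus \theta$ are conjugate by a unitary multiplier.
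\item Every element of $KK(B, D)$ is the class of a Cuntz pair $(\theta + c, \theta)$, where $c(B) \subseteq D \otimes \K$.
\item If a Cuntz pair $(\varphi, \psi)$ has class zero in $KK(B, D)$, then $\varphi \oplus \theta$ and $\psi \oplus \theta$ are approximately unitarily equivalent by unitaries in $(D \otimes \K)^+$.
\end{enumerate}
\end{theorem}

We will need the following form of an argument of Spielberg \cite{Spielberg}; see also \cite{BD}.

\begin{lemma}\label{lem:Spielberg}
Let $I$ be an ideal in a separable nuclear algebra $A$, with extension class $\delta$. Suppose $\varphi : I \to D$ is a non-degenerate embedding into an AF-algebra with $[\varphi] \circ \delta = 0$, and $\psi : A/I \to E$ is an embedding into a separable algebra. Then there are a split extension
\[ 0 \to D \otimes \K \to E' \to E \to 0 \]
and an embedding $\psi' : A \to E'$ lifting $\psi$. The preimage in $E'$ of any AF-subalgebra of $E$ is AF.
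\end{lemma}

\begin{proof}
Extend $\varphi$ to $\bar\varphi : A \to M(D)$, and view $M(D)$ as a corner of $M(D \otimes \K)$. The associated Busby map has class zero. Let $\rho$ be an ample representation of $E$, and regard $\psi$ as a map on $A$. By Theorem \ref{thm:absorption}(2), there is a unitary multiplier $u$ such that
\[ \psi'(a) := u (\bar\varphi(a) \oplus \rho\psi(a)) u^* \in (0 \oplus \rho\psi(a)) + D \otimes \K \qquad (a \in A). \]
Take $E' = (0 \oplus \rho)(E) + D \otimes \K$. The last assertion holds because extensions of AF-algebras by AF-algebras are AF.
\end{proof}

\section{Traces and Multiplier Algebras}\label{sec:traces}

Here we show that a tracial state on a separable, unital, nuclear algebra $A$ determines an element of $KK(A, M(\cQ_0))$. We then use the UCT for this group to construct embeddings.

The algebra $\cQ_0$ is the AF-algebra with dimension range $\Q \cap [0,1)$. In particular it is unique up to isomorphism, $\cQ_0 \otimes \cQ_0 \cong \cQ_0$, and $\cQ_0 \otimes \K \cong \cQ \otimes \K$. Put $\cC = M(\cQ_0)/\cQ_0$. We use the following facts from \cite{Elliott, Goodearl, LinCorona, RordamIdeals}.
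\begin{itemize}
\item The algebra $\cC$ is simple and purely infinite. Hence the extension $\tr$ of the trace of $\cQ_0$ is the only tracial state on $M(\cQ_0)$. It is faithful.
\item The trace identifies $K_0(M(\cQ_0))$ with $\R$, and $K_1(M(\cQ_0)) = 0$. Thus $K_0(\cC) = \R/\Q$, $[1_\cC] = 0$, and $K_1(\cC) = 0$.
\item There is exactly one ideal strictly between $\cQ \otimes \K$ and $M(\cQ \otimes \K)$. It is generated by the positive elements of finite trace.
\end{itemize}
By Lemma \ref{lem:acyclic}, condition (2) of Theorem A says that $\mathrm{U}(\cQ)$ and $\mathrm{U}(M(\cQ_0))$ hold. By the six-term sequence, this is equivalent to $\mathrm{U}(\cQ)$ together with $\mathrm{U}(\cC)$.

We rely on two classification theorems. The first is Schafhauser's embedding theorem \cite{SchAF}; see also \cite[Corollary 4.1]{SchSurvey}.

\begin{theorem}\label{thm:Schafhauser}
Suppose $A$ is separable, unital, and nuclear, satisfies the UCT, and has a faithful tracial state $\tau$. Let $V \subseteq \R$ be a countable rational subspace containing $\tau_*(K_0(A))$. Then $A$ has a unital trace-preserving embedding into the unital AF-algebra with ordered $K_0$-group $(V, 1)$.
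\end{theorem}

\begin{theorem}\label{thm:Kirchberg}
Suppose $A$ is separable, unital, and nuclear.
\begin{enumerate}
\item If $P$ is unital, simple, and purely infinite, then every $x \in KK(A, P)$ with $x_*[1] = [1]$ is the class of a unital embedding.
\item Two unital embeddings $A \to \cC$ with the same $KK$-class are unitarily equivalent.
\end{enumerate}
\end{theorem}

With asymptotic unitary equivalence in (2), this is Kirchberg's classification theorem; see \cite[Theorem 8.3.3]{RordamBook} and \cite{GabeClass}. In a corona algebra, asymptotic unitary equivalence implies unitary equivalence \cite[Section 1]{PW}. The resulting extension theory is developed in \cite{GLN}.

The next proof uses the Lebesgue trace on a cone, as in \cite{TWW}.

\begin{lemma}\label{lem:existence}
If $A$ is separable, unital, and nuclear and $\tau$ is a tracial state on $A$, then there is a unital $*$-homomorphism $\chi : A \to M(\cQ_0)$ with $\tr \circ \chi = \tau$. If $\tau$ is faithful, we may take $\chi$ to be injective modulo $\cQ_0$.
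\end{lemma}

\begin{proof}
After passing to a quotient, we may assume $\tau$ is faithful. Let $CA = C_0((0,1], A)$. By Theorem \ref{thm:Schafhauser}, there is a unital embedding $(CA)^+ \subseteq \cQ$ which induces the trace $f \mapsto \int_0^1 \tau(f(t)) \, dt$. Define $h \in CA$ by $h(t) = t1$. Then $\tr(h^{1/n}) \to 1$ and $h$ is not invertible, so we may identify $\overline{h \cQ h}$ with $\cQ_0$.

Let $\chi$ be the inclusion $A \subseteq M(CA) \subseteq M(\cQ_0)$. For $a \in A$, we have $\tr(a) = \lim_n \tr(h^{1/n} a) = \tau(a)$. Also $\|a - h^{1/n} a\| = \|a\|$ for all $n$, so $A \cap \cQ_0 = 0$.
\end{proof}

\begin{proposition}\label{prop:uniqueness}
Suppose $A$ is separable, unital, and nuclear. If $\varphi_0, \varphi_1 : A \to M(\cQ_0)$ are unital $*$-homomorphisms with $\tr \circ \varphi_0 = \tr \circ \varphi_1$, then $[\varphi_0] = [\varphi_1]$ in $KK(A, M(\cQ_0))$.
\end{proposition}

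\begin{proof}
Write $M = M(\cQ_0)$. For a finite set $F \subseteq A$ and $\eta > 0$, an \emph{$(F, \eta)$-intertwiner} is a contraction $v \in M$ such that
\[ \tr(1 - v^*v) < \eta \qquad \text{and} \qquad \|v \varphi_0(a) - \varphi_1(a) v\| < \eta \quad (a \in F). \]
We first show that for all $F$ and $\eta$,
\begin{enumerate}
\item[(a)] there is an $(F, \eta)$-intertwiner, and
\item[(b)] there are $F'$ and $\eta'$ such that any two $(F', \eta')$-intertwiners are joined by a path of $(F, \eta)$-intertwiners of length at most $\pi + 2$.
\end{enumerate}

The norm ultrapower $M_\omega$ maps onto the tracial ultrapower $R^\omega$ of the hyperfinite II$_1$ factor. This map and its matrix amplifications are surjective on relative commutants of separable subalgebras \cite[Section 4]{KRcentral}. By Connes's theorem, $\varphi_0$ and $\varphi_1$ are conjugate by a unitary $u \in R^\omega$ (see \cite[Section 1]{SchAF}). Lift $u \otimes e_{21}$ to a contraction in $M_2(M_\omega)$ which commutes with $(\varphi_0 \oplus \varphi_1)(A)$. A representing sequence for its $(2,1)$-entry gives (a).

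If (b) fails, there are sequences of intertwiners $v_k$ and $v_k'$, for sets increasing to a dense subset of $A$ and tolerances tending to zero, which are not joined by such paths. They define exact intertwiners $v, v' \in M_\omega$ with unitary images in $R^\omega$. The image of $v^*v'$ belongs to the von Neumann algebra $R^\omega \cap \varphi_0(A)'$. It is therefore the image of $e^{ih}$ for some $h = (h_k) \in M_\omega \cap \varphi_0(A)'$ with $h_k = h_k^*$ and $\|h_k\| \leq \pi$. Follow the path $v_k e^{ith_k}$, $0 \leq t \leq 1$, and then the line segment from $v_k e^{ih_k}$ to $v_k'$. Along $\omega$, the endpoints of this segment approach each other in the trace $2$-norm. Hence the whole path consists of $(F, \eta)$-intertwiners for $\omega$-almost every $k$, which is a contradiction.

We now apply an Eilenberg swindle. Choose increasing finite sets $F_n \subseteq A$ with dense union. By (a) and (b), there are contractions $v_n$, $n \geq 1$, and $(\pi+2)$-Lipschitz paths $v_n(t)$, $0 \leq t \leq 1$, of $(F_n, 2^{-n})$-intertwiners from $v_n$ to $v_{n+1}$. Put $v_0(t) = t v_1$, and define diagonal multipliers of $\cQ_0 \otimes \K$ by
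\[ V_t = \bigoplus_{n \geq 0} v_n(t), \qquad \Phi_i(a) = \bigoplus_{n \geq 0} \varphi_i(a). \]
The path $V_t$ is norm continuous.

Let $\cJ$ be the ideal of $M(\cQ_0 \otimes \K)$ generated by $e = 1 \otimes e_{00}$. Since $e \notin \cQ_0 \otimes \K$, the ideal $\cJ$ contains every positive element of finite trace. It therefore contains
\[ 1 - V_t^* V_t, \qquad 1 - V_t V_t^*, \qquad V_t \Phi_0(a) - \Phi_1(a) V_t, \]
the last because its diagonal entries tend to zero in norm. Choose a separable unital subalgebra of $M(\cQ_0 \otimes \K)$ containing $e$, the unilateral shift, the $V_t$, and the $\Phi_i(A)$. Take it large enough that the displayed elements lie in the ideal $\cJ_0$ which $e$ generates in this subalgebra.

Then $(\Phi_0, \Phi_1, V_t)$ is an operator homotopy of Kasparov $(A, \cJ_0)$-cycles. The cycle at $t = 0$ is the direct sum of $(\varphi_0, \varphi_1, 0)$ and a shifted copy of the cycle at $t = 1$. Thus $[\varphi_0] = [\varphi_1]$ in $KK(A, \cJ_0)$. As $e \cJ_0 e \subseteq M$ is a full corner of $\cJ_0$, the same equality holds in $KK(A, e\cJ_0 e)$, and hence in $KK(A, M)$.
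\end{proof}

Recall that a densely finite, lower semicontinuous trace $\tau$ on $B$ induces a homomorphism $\tau_* : K_0(B) \to \R$, which is natural for trace-preserving maps. If $p$ and $q$ are projections over $B^+$ and $p - q$ has entries in the Pedersen ideal of $B$, then $\tau_*([p] - [q]) = \tau(p - q)$.

\begin{proposition}\label{prop:tracial}
Assume $\mathrm{U}(\cQ)$ and $\mathrm{U}(\cC)$. Suppose $B$ is separable and nuclear and has a faithful, densely finite, lower semicontinuous trace $\tau$. Then there is a non-degenerate embedding $\varphi : B \to D$ into an AF-algebra such that $K_0(D)$ is a rational vector space and $\varphi_*(\ker \tau_*) = 0$.
\end{proposition}

\begin{proof}
Suppose first that $B$ is unital and $\tau$ is a state. Let $\chi$ be as in Lemma \ref{lem:existence}, and let $\pi : B \to \cC$ be the induced embedding. Choose a countable rational subspace $V \subseteq K_0(\cC)$ containing $\pi_*(K_0(B))$. Let $P$ be the unital UCT Kirchberg algebra with $(K_0(P), [1], K_1(P)) = (V, 0, 0)$.

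By the UCT and Theorem \ref{thm:Kirchberg}(1), there is a unital embedding $\beta : P \to \cC$ inducing the inclusion of $V$. Proposition \ref{prop:rational} and Lemma \ref{lem:acyclic} show that $\gamma_{B,P}$ is surjective, so there is also a unital embedding $\alpha : B \to P$ with $\beta_* \alpha_* = \pi_*$. By $\mathrm{U}(\cC)$, we have $[\beta\alpha] = [\pi]$. After conjugating $\beta$, we may assume $\beta\alpha = \pi$.

The preimage of $\beta(P)$ in $M(\cQ_0)$ now contains $\chi(B)$. It is an extension of $P$ by $\cQ_0$, so it is separable and nuclear and satisfies the UCT. Theorem \ref{thm:Schafhauser} applies to this preimage. We obtain a trace-preserving embedding of $B$ into a simple unital AF-algebra $D_0$ whose trace identifies $K_0(D_0)$ with a rational subspace of $\R$.

In general, let $b \in B$ be a strictly positive contraction, and write $d_\tau$ for the dimension function of $\tau$. Choose orthogonal non-zero projections $q_n \in \cQ$ with $\tr(q_n) \, d_\tau((b - 1/n)_+) \leq 2^{-n}$. The element
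\[ \sum_n 2^{-n} (b - 1/n)_+ \otimes q_n \]
generates a full hereditary subalgebra $B_0$ of $B \otimes \cQ$ on which $\tau \otimes \tr$ is bounded. The stable isomorphism theorem \cite{LBrown} gives a trace-preserving embedding $B \to B_0 \otimes \K$. Extend the trace of $B_0$ to a faithful finite trace on $B_0^+$ and apply the first part. This embeds $B$ into $D_0 \otimes \K$, preserving the trace up to a scalar. Let $D$ be the hereditary subalgebra generated by the image.
\end{proof}

\section{Embedding Stably Finite Algebras}\label{sec:embedding}

This section proves that (2) implies (1) in Theorem A. We begin by producing traces which vanish on an index map. The construction follows the usual route from states on the Cuntz semigroup to traces, using a preorder in which copies of the unit may be cancelled.

\begin{proposition}\label{prop:trace}
Suppose $A$ is separable, nuclear, and stably finite. Let $I$ be an ideal, and let $h \in I_+$ and $t_0 > 0$ be such that $a = (h - t_0)_+ \neq 0$. Suppose $I$ is the smallest ideal which contains $a$ and has stably finite quotient. Then $I$ has a non-zero, densely finite, lower semicontinuous trace $\tau$ such that $\tau_*$ vanishes on the range of $\partial : K_1(A/I) \to K_0(I)$.
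\end{proposition}

\begin{proof}
For $x, y \in \Cu(A^+)$, write $x \preccurlyeq y$ if $x + n[1] \leq y + n[1]$ for some $n$. This preorder is compatible with addition. If $v \in M_n(A^+)$ is a contraction and $0 < s < t < 1$, then
\begin{equation}\label{eq:defect}
[(1 - vv^* - t)_+] \preccurlyeq [(1 - v^*v - s)_+].
\end{equation}
Indeed, put $z = [(v^*v - 1 + t)_+] = [(vv^* - 1 + t)_+]$. Functional calculus gives
\[ [(1 - vv^* - t)_+] + z \leq n[1] \leq z + [(1 - v^*v - s)_+], \]
and \eqref{eq:defect} follows.

Let $\Sigma \subseteq \Cu(I)$ be the semigroup of elements dominated by some $[(b - s)_+]$, where $b \in (I \otimes \K)_+$ and $s > 0$. Put
\[ \Sigma_0 = \{ x \in \Sigma : x \preccurlyeq k[a] \text{ for some } k \}. \]
We claim that $\Sigma_0 = \Sigma$. Let $J \subseteq I$ be the ideal such that $J \otimes \K$ is generated by the positive elements with class in $\Sigma_0$. Then $a \in J$, and $[(b - s)_+] \in \Sigma_0$ for all $b \in (J \otimes \K)_+$ and $s > 0$. Suppose a contraction $v \in M_n(A^+)$ is an isometry modulo $J$. Since $A/I$ is stably finite, $1 - vv^* \in M_n(I)$. By \eqref{eq:defect}, the class of $(1 - vv^* - \frac12)_+$ belongs to $\Sigma_0$, so $v$ is unitary modulo $J$. Thus $A/J$ is stably finite. Hence $J = I$, which proves the claim.

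Next, suppose $(k+1)[a] \preccurlyeq k[a]$ for some $k$. Then $l[a] \preccurlyeq k[a]$ for all $l$. Put $b = (h - t_0/2)_+$, so that $[a] \ll [b] \in \Sigma_0$. For some $n$ we have
\[ (k+1)[b] + n[1] \leq k[a] + n[1] \ll k[b] + n[1] =: x. \]
In particular $x \ll x$. As $A^+$ is stably finite, $x$ is the class of a projection \cite[Theorem 3.5]{BC}. But $x + [b] \leq x$ makes this projection infinite \cite[Lemma 3.1]{KRinfinite}, which is a contradiction.

The Goodearl--Handelman theorem, in the form of \cite[Proposition 2.1]{OPR}, now gives an additive $\preccurlyeq$-preserving map $f : \Sigma \to [0, \infty)$ with $f([a]) = 1$. Its regularization
\[ d(x) = \sup \{ f(x') : x' \ll x \} \qquad (x \in \Cu(I)) \]
is the dimension function of a lower semicontinuous $2$-quasitrace $\tau$ \cite[Section 4]{ERS}. Since $I$ is exact, $\tau$ is a trace by Haagerup's theorem (see \cite[Remark 2.29(i)]{BlaK}). It is densely finite because $d \leq f$ on $\Sigma$, and it is non-zero because $d([h]) \geq 1$.

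Finally, let $v \in M_n(A^+)$ be a contraction lifting a unitary $u \in M_n(A^+/I)$. For $0 < s < s' < t < 1$, inequality \eqref{eq:defect} gives
\[ d([(1 - vv^* - t)_+]) \leq f([(1 - v^*v - s')_+]) \leq d([(1 - v^*v - s)_+]). \]
Let $t$ decrease to $s$, and then interchange $v$ and $v^*$. We find that $d$ takes the same value on $[(1 - vv^* - s)_+]$ and $[(1 - v^*v - s)_+]$. Integration over $s \geq \frac12$ yields
\[ \tau\big((1 - vv^* - \tfrac12)_+\big) = \tau\big((1 - v^*v - \tfrac12)_+\big). \]
Put $w = v g(v^*v)$, where $g(\lambda) = \min(\sqrt{2}, \lambda^{-1/2})$. This is another contractive lift of $u$, and
\[ 1 - w^*w = 2(1 - v^*v - \tfrac12)_+, \qquad 1 - ww^* = 2(1 - vv^* - \tfrac12)_+. \]
We have $\partial[u] = [p] - [1_n \oplus 0]$, where
\[ p = \begin{pmatrix} ww^* & w(1 - w^*w)^{1/2} \\ (1 - w^*w)^{1/2} w^* & 1 - w^*w \end{pmatrix}. \]
The entries of $p - (1_n \oplus 0)$ lie in the Pedersen ideal of $I$. Therefore $\tau_*(\partial[u]) = \tau(1 - w^*w) - \tau(1 - ww^*) = 0$.
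\end{proof}

Until the end of the proof of Proposition \ref{prop:local}, fix a separable, nuclear, stably finite algebra $A$, a finite set $F \subseteq A$, and $\varepsilon > 0$. Maps defined on quotients of $A$ will also be regarded as maps on $A$.

\begin{definition}
An ideal $I$ of $A$ is \emph{good} if there are a separable, nuclear, stably finite algebra $E$, an AF-subalgebra $C \subseteq E$, and a $*$-homomorphism $\psi : A \to E$ with kernel $I$ such that $\dist(\psi(a), C) < \varepsilon$ for all $a \in F$.
\end{definition}

We aim to show that the zero ideal is good. For ideals $I$ and $J$ of $A$, put
\[ \Delta(I, J) = \inf \, \max_{a \in F} \|\theta_I(a) - \theta_J(a)\|, \]
where the infimum is over ample representations $\theta_I$ of $A/I$ and $\theta_J$ of $A/J$ on a common Hilbert space. By Theorem \ref{thm:absorption}(1), fixing $\theta_I$ does not change the infimum.

\begin{lemma}\label{lem:continuity}
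If ideals $I_n$ decrease with intersection $I_\infty$, or increase with union dense in $I_\infty$, then $\Delta(I_n, I_\infty) \to 0$.
\end{lemma}

\begin{proof}
In both cases $\|a + I_n\| \to \|a + I_\infty\|$ for all $a \in A^+$. The algebras $A^+/I_n$ therefore form a separable, unital, continuous field of nuclear algebras over $\Nbar$. By Blanchard's theorem \cite{Blanchard}, such a field has a unital $C(\Nbar)$-linear embedding into $C(\Nbar) \otimes \cO_2$. Compose the embeddings of the fibres with a unital representation of $\cO_2$ on a separable Hilbert space. This gives ample representations $\theta_n$ of $A/I_n$ such that $\theta_n(a) \to \theta_\infty(a)$ in norm for all $a \in A$.
\end{proof}

The next lemma is the main step. Its conclusion involves the same tolerance $\varepsilon$ as its hypothesis, since the new error can be made almost orthogonal to the old one.

\begin{lemma}\label{lem:nearby}
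Assume $\mathrm{U}(\cQ)$. Suppose $I$ is good, $J \subseteq I$ is an ideal with $A/J$ stably finite, and $\Delta(I, J) < \varepsilon/4$. Then $J$ is good.
\end{lemma}

\begin{proof}
Put $B = A/J$. We first embed $B$ into a stably finite algebra by a map whose $KK$-class comes from an AF-subalgebra. Let $L = B^+ \otimes \K \otimes \cQ$, and let $\iota : B \to L$ be the map $b \mapsto b \otimes e_{00} \otimes 1$. Choose a sequence of orthogonal projections in $B^+ \otimes \K$ whose classes generate $K_0(B^+)$, and let $D_0 \subseteq L$ be the tensor product of their closed span with $\cQ$.

The inclusion $\lambda : D_0 \to L$ induces a surjection of rational vector spaces on $K_0$, and this surjection splits. By Proposition \ref{prop:rational} and Lemma \ref{lem:acyclic}, there is $y \in KK(B, D_0)$ such that
\[ z = [\iota] - [\lambda] \circ y \in KK(B, L) \cong KK^1(SB, L) \]
vanishes on $K_0(B)$. Realize $z$ by an extension
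\[ 0 \to L \to G_0 \to SB \to 0. \]
The boundary map into $K_0(L)$ is zero, so $G_0$ is stably finite by Lemma \ref{lem:finite}. Put $G = G_0^+$ and $D = D_0^+ \subseteq G$. Then $G$ is separable, nuclear, and stably finite, and $D$ is a unital AF-subalgebra. The images of $[\iota]$ and $y$ in $KK(B, G)$ agree.

Let $\psi : A \to E \supseteq C$ witness that $I$ is good, and let $\rho$ be an ample representation of $E$ on $\cH$. There is an ample representation $\theta$ of $B$ on $\cH$ such that
\[ \|\theta(a) - \rho\psi(a)\| < \varepsilon/4 \qquad (a \in F). \]
By Theorem \ref{thm:absorption}(3), the image of $y$ in $KK(B, D)$ is represented by a Cuntz pair $(\theta + c, \theta)$ with $c(B) \subseteq D \otimes \K(\cH)$. The Cuntz pair $(\theta \oplus \iota, (\theta + c) \oplus 0)$ has class zero in $KK(B, G)$. Put $\cH' = \cH \oplus \mathbb{C} \oplus \cH$. Theorem \ref{thm:absorption}(4) gives a unitary $w \in (G \otimes \K(\cH'))^+$ such that
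\[ \big\| w \, (\theta \oplus \iota \oplus \theta)(a) \, w^* - ((\theta + c) \oplus 0 \oplus \theta)(a) \big\| < \varepsilon/4 \qquad (a \in F). \]

Let $\rho' = \rho \oplus 0 \oplus \rho$, and define
\begin{gather*}
E' = \rho'(E) + G \otimes \K(\cH'), \qquad C' = \rho'(C) + D \otimes \K(\cH'), \\
\psi'(a) = w \, (\rho\psi(a) \oplus \iota(a) \oplus \rho\psi(a)) \, w^*.
\end{gather*}
The algebra $E'$ is a split extension of $E$ by $G \otimes \K$, so it is separable, nuclear, and stably finite. The subalgebra $C'$ is AF, and $\psi' : A \to E'$ has kernel $J$. For $a \in F$, the preceding estimates give
\[ \psi'(a) = \rho'\psi(a) + (c(a) \oplus 0 \oplus 0) + r, \qquad r \in G \otimes \K(\cH'), \quad \|r\| < 3\varepsilon/4. \]

Choose $x \in C$ with $\|\psi(a) - x\| < \varepsilon$, and put $b = \rho'(\psi(a) - x)$. For every finite rank projection $p$ on $\cH'$, we have
\[ b - (1-p)b(1-p) \in 1 \otimes \K(\cH') \subseteq C'. \]
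Consequently,
\begin{align*}
\dist(\psi'(a), C') &\leq \|(1-p)b(1-p) + r\| \\
&\leq \max(\|b\|, \|r\|) + \|r - prp\|.
\end{align*}
The last term tends to zero as $p$ increases to $1$. Hence $\dist(\psi'(a), C') < \varepsilon$.
\end{proof}

\begin{proposition}\label{prop:local}
If $\mathrm{U}(\cQ)$ and $\mathrm{U}(\cC)$ hold, then the zero ideal is good.
\end{proposition}

\begin{proof}
The ideal $A$ is good, and taking direct sums shows that finite intersections of good ideals are good. Let $I$ be the intersection of all good ideals. By separability, $I$ is the intersection of a decreasing sequence of good ideals. The ideals with stably finite quotient are closed under arbitrary intersections, so $A/I$ is stably finite. By Lemmas \ref{lem:continuity} and \ref{lem:nearby}, $I$ is good.

Suppose $I \neq 0$, and let $h \in I$ be strictly positive. Let $J_n$ be the smallest ideal which contains $(h - 1/n)_+$ and has stably finite quotient. The $J_n$ increase, and their union is dense in $I$. By the same two lemmas, $J_n$ is good for large $n$. Thus $J_n = I$ for large $n$, and Proposition \ref{prop:trace} provides a non-zero trace $\tau$ on $I$ with $\tau_* \circ \partial = 0$.

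Let $J = \{x \in I : \tau(x^*x) = 0\}$, a proper ideal of $I$. Apply Proposition \ref{prop:tracial} to the induced trace on $I/J$ to obtain $\varphi : I/J \to D$. Let $\delta \in KK^1(A/I, I/J)$ be the class of the extension $A/J$. Then $[\varphi] \circ \delta$ induces zero on $K$-theory. By Proposition \ref{prop:rational} and Lemma \ref{lem:acyclic}, we have $[\varphi] \circ \delta = 0$.

Now let $\psi : A/I \to E \supseteq C$ witness that $I$ is good. Lemma \ref{lem:Spielberg} gives an embedding $\psi' : A/J \to E'$ lifting $\psi$. The split extension $E'$ is separable, nuclear, and stably finite. The preimage $C'$ of $C$ is AF, and $\dist(\psi'(a), C') = \dist(\psi(a), C)$ for $a \in A$. Hence $J$ is good, contrary to the definition of $I$.
\end{proof}

\begin{theorem}\label{thm:sufficiency}
If $\mathrm{U}(\cQ)$ and $\mathrm{U}(\cC)$ hold, then every separable, nuclear, stably finite $C^*$-algebra $A$ is AF-embeddable.
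\end{theorem}

\begin{proof}
Put $A_1 = A$. Suppose separable, nuclear, stably finite algebras $A_1 \subseteq \cdots \subseteq A_n$ have been chosen, each with a dense sequence. By Proposition \ref{prop:local}, there is another such algebra $A_{n+1} \supseteq A_n$ in which the first $n$ terms of these $n$ sequences are within $1/n$ of an AF-subalgebra. The inductive limit is separable and locally approximated by finite dimensional subalgebras. It is AF by Bratteli's theorem.
\end{proof}

\section{Crossed Products and Necessity of the UCT}\label{sec:necessity}

We now encode an arbitrary element of $KK(N, \cQ)$ or $KK(N, \cC)$, with $N$ acyclic, in a stably finite algebra. An AF-embedding of that algebra will force the element to vanish, for the following reasons.

\begin{lemma}\label{lem:obstruction}
Suppose $E$ is nuclear and AF-embeddable.
\begin{enumerate}
\item The class of any embedding $j : \cQ \otimes \K \to E$ has a left inverse in $KK$.
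\item Assume $\mathrm{U}(\cQ)$, and let $E$ be unital. Then $E$ has a tracial state $\sigma$ with the following property. If $\chi : E \to M(\cQ_0)$ is a unital $*$-homomorphism with $\tr \circ \chi = \sigma$, then $[\chi] \circ z = 0$ for all acyclic $N$ and all $z \in KK(N, E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi : E \to D$ be an embedding into a $\cQ$-stable AF-algebra. The map $(\psi j)_* : \Q \to K_0(D)$ is non-zero, so it has a linear left inverse. By the UCT, this lifts to a left inverse of $[\psi j]$, which proves (1).

For (2), cut down so that $\psi$ is unital. The algebra $D$ has a tracial state, so Lemma \ref{lem:existence} gives a unital $*$-homomorphism $\xi : D \to M(\cQ_0)$. Put $\sigma = \tr \circ \xi \circ \psi$. By Proposition \ref{prop:uniqueness}, $[\chi] = [\xi] \circ [\psi]$. By Proposition \ref{prop:rational}, $KK(N, D) = 0$.
\end{proof}

Every separable nuclear algebra is $KK$-equivalent to a unital Kirchberg algebra \cite[Proposition 8.4.5]{RordamBook}. It therefore suffices to test $\mathrm{U}(\cQ)$ and $\mathrm{U}(\cC)$ on a unital Kirchberg algebra $P$ with $K_*(P) = 0$, in either parity. Fix such a $P$. For a unital embedding $\pi : P \to \cC$, let $T_\pi \subseteq M(\cQ_0)$ be the preimage of $\pi(P)$. There is an extension
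\[ 0 \longrightarrow \cQ_0 \longrightarrow T_\pi \overset{q}{\longrightarrow} P \longrightarrow 0. \]
The algebra $T_\pi$ is nuclear, has exactly one non-trivial ideal, and satisfies $K_1(T_\pi) = 0$. The faithful trace $\tr$ is its only tracial state. By Theorem \ref{thm:Kirchberg}(1), the class $[\pi] \in KK(P, \cC)$ can be prescribed arbitrarily.

\begin{lemma}\label{lem:model}
If $[\pi] = 0$, then $T_\pi$ embeds unitally into $\cQ$, and $[q]$ has a right inverse in $KK$.
\end{lemma}

\begin{proof}
There are unital embeddings $P \to \cO_2 \to \cC$. By Theorem \ref{thm:Kirchberg}(2), their composition is unitarily equivalent to $\pi$. Thus $\pi(P)$ lies in a unital copy of $\cO_2$. The preimage of this copy in $M(\cQ_0)$ satisfies the UCT and has the same $K$-theory as its ideal $\cQ_0$. It embeds unitally into $\cQ$ by Theorem \ref{thm:Schafhauser}. The extension class of $T_\pi$ is pulled back from $KK^1(\cO_2, \cQ_0) = 0$, which gives the second assertion.
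\end{proof}

\begin{proposition}\label{prop:crossed}
Statement \textup{(2)} of Theorem B implies $\mathrm{U}(\cQ)$ and $\mathrm{U}(\cC)$.
\end{proposition}

\begin{proof}
Let $y \in KK(P, \cQ)$, and let $T = T_\pi$ with $[\pi] = 0$. Represent $y \circ [q]$ by a Cuntz pair $\varphi, \psi : T \to M(\cQ \otimes \K)$. Put $I = \cQ \otimes \K \otimes \K(\ell^2(\Z))$. Let $\Phi : T \to M(I)$ be the diagonal map with entries $\varphi$ in negative positions and $\psi$ in the remaining positions. If $U$ is the bilateral shift to the right, then $(U \Phi U^*, \Phi)$ is a Cuntz pair with class $y \circ [q]$. Define
\begin{gather*}
A = \{ (m, b) \in M(I) \oplus T : m - \Phi(b) \in I \}, \\
\alpha(m, b) = (U m U^*, b).
\end{gather*}
Let $j : I \to A$ be the inclusion, and let $s(b) = (\Phi(b), b)$. Then $A$ is a split extension of $T$ by $I$. It is nuclear, and it is AF-embeddable by Lemmas \ref{lem:model} and \ref{lem:Spielberg}. The automorphism $\alpha$ satisfies
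\begin{equation}\label{eq:automorphism}
[\alpha j] = [j], \qquad [\alpha s] - [s] = [j] \circ y \circ [q].
\end{equation}

Since $K_*(P) = 0$, it follows that $\alpha$ acts trivially on $K_*(A)$. The Pimsner--Voiculescu sequence shows that $K_0(A)$, and hence $K_0(I)$, injects into $K_0(A \rtimes_\alpha \Z)$. The crossed product is an extension of $T \otimes C(\T)$ by $I \rtimes \Z \cong I \otimes C(\T)$, and $K_0(I \otimes C(\T)) = K_0(I)$. It is therefore stably finite by Lemma \ref{lem:finite}, and so it is AF-embeddable by assumption.

The inclusion $i : A \to A \rtimes_\alpha \Z$ satisfies $[i\alpha] = [i]$. By \eqref{eq:automorphism}, we have $[ij] \circ y \circ [q] = 0$. Lemmas \ref{lem:obstruction}(1) and \ref{lem:model} give $y = 0$. This proves $\mathrm{U}(\cQ)$.

Now let $x \in KK(SP, \cC)$, and view $SP$ as an ideal of $P \otimes C(\T)$. By split exactness and Theorem \ref{thm:Kirchberg}(1), there is a unital embedding $\Pi : P \otimes C(\T) \to \cC$ whose class restricts to $x$ on $SP$ and to zero on $P \otimes 1$. Let $\pi$ be its restriction to $P \otimes 1$, and put $T = T_\pi$. This algebra is AF-embeddable by Lemma \ref{lem:model}.

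The unitary group of $\cC$ is connected, so the image of the generator of $C(\T)$ lifts to a unitary $u \in M(\cQ_0)$. Conjugation by $u$ is an automorphism of $T$. Let $E = T \rtimes \Z$, with implementing unitary $U$. Then $E$ has a faithful trace, so it is stably finite and hence AF-embeddable. There is an extension
\[ 0 \to \cQ_0 \otimes C(\T) \to E \to P \otimes C(\T) \to 0, \]
in which $aU^n$ corresponds to $au^n \otimes \id_\T^n$ for $a \in \cQ_0$. Let $\chi : E \to M(\cQ_0)$ be the identity on $T$ and send $U$ to $u$. It induces $\Pi$ on the quotients. By $\mathrm{U}(\cQ)$ and the six-term sequence, the class of the inclusion $SP \to P \otimes C(\T)$ lifts to some $z \in KK(SP, E)$. Then $x$ is the image of $[\chi] \circ z$ in $KK(SP, \cC)$.

Let $\sigma$ be the trace on $E$ given by Lemma \ref{lem:obstruction}(2). As $P \otimes C(\T)$ has no tracial state, $\sigma$ is determined by its restriction to $\cQ_0 \otimes C(\T)$. This restriction is $\tr \otimes \mu$ for a probability measure $\mu$. By Lemma \ref{lem:existence}, applied to the continuous functions on an interval, there is a self-adjoint $k \in M(\cQ_0)$ such that $e^{ik}$ has distribution $\mu$. Define a homotopy
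\[ \chi_t : E \to M(\cQ_0 \otimes \cQ_0) \cong M(\cQ_0) \qquad (0 \leq t \leq 1) \]
by $\chi_t(a) = a \otimes 1$ for $a \in T$ and $\chi_t(U) = u \otimes e^{itk}$. Then $\tr \circ \chi_0 = \tr \circ \chi$ and $\tr \circ \chi_1 = \sigma$. By Proposition \ref{prop:uniqueness}, $[\chi] = [\chi_0] = [\chi_1]$. The choice of $\sigma$ gives $[\chi] \circ z = 0$, and so $x = 0$.
\end{proof}

The simple algebra in the next proof is a variant of those used by Dadarlat to study the UCT in \cite{DadUCT}.

\begin{proposition}\label{prop:oneideal}
Statement \textup{(3)} of Theorem B implies $\mathrm{U}(\cQ)$ and $\mathrm{U}(\cC)$.
\end{proposition}

\begin{proof}
Let $y \in KK^1(P, \cQ)$. Choose $\pi$ with $[\pi] = 0$, and put $B = T_\pi \otimes \cQ$. By Lemma \ref{lem:model}, there is a unital embedding $\beta : B \to 1 \otimes \cQ \subseteq B$. Let $B_\infty$ be the inductive limit of the algebras $M_{2^n}(B)$ under the amplifications of $b \mapsto b \oplus \beta(b)$. It is nuclear and stably finite, and $K_1(B_\infty) = 0$. It is simple because each connecting map sends non-zero elements to full elements.

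Identify $\cQ \otimes \cQ$ with $\cQ$, and put
\[ y' = (y \circ [q]) \otimes \id_\cQ \in KK^1(B, \cQ). \]
Since $KK^1(\cQ, \cQ) = 0$, we have $y' \circ [\beta] = 0$. Thus $y'$ is invariant under the connecting maps. By the Milnor sequence, it is the restriction of some $y'' \in KK^1(B_\infty, \cQ)$. Realize $y''$ by an essential extension
\[ 0 \longrightarrow \cQ \otimes \K \overset{j}{\longrightarrow} E \longrightarrow B_\infty \longrightarrow 0. \]
Then $E$ has exactly one non-trivial ideal and is stably finite by Lemma \ref{lem:finite}. Hence it is AF-embeddable. Since $[j] \circ y'' = 0$, Lemma \ref{lem:obstruction}(1) gives $y'' = 0$. Therefore $y \circ [q] = 0$, and $y = 0$ by Lemma \ref{lem:model}. This proves $\mathrm{U}(\cQ)$.

Now let $x \in KK(P, \cC)$, and choose $\pi$ with $[\pi] = x$. By assumption, $T_\pi$ is AF-embeddable. Since $KK^1(P, \cQ_0) = 0$, there is $z \in KK(P, T_\pi)$ with $[q] \circ z = [\id_P]$. As $T_\pi$ has a unique tracial state, Lemma \ref{lem:obstruction}(2) applies to the inclusion $\chi : T_\pi \to M(\cQ_0)$. Thus $[\chi] \circ z = 0$, and passing to $\cC$ gives $x = 0$.
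\end{proof}

\begin{proof}[Proof of Theorems A and B]
Cuntz--Pimsner algebras over nuclear algebras are nuclear \cite[Section 7]{Katsura}, and they include crossed products by $\Z$. Hence the AF-embedding conjecture implies statements (1) and (3) of Theorem B, and (1) implies (2). By Propositions \ref{prop:crossed} and \ref{prop:oneideal}, each of (2) and (3) implies $\mathrm{U}(\cQ)$ and $\mathrm{U}(\cC)$. As noted in Section \ref{sec:traces}, these two conditions together are equivalent to statement (2) of Theorem A. They imply the AF-embedding conjecture by Theorem \ref{thm:sufficiency}.
\end{proof}

\section{Applications to Nuclear $C^*$-Algebras}\label{sec:applications}

The consequences listed in Theorem C need only the coefficient algebra $\cQ$.

\begin{proof}[Proof of Theorem C]
Theorem A gives $\mathrm{U}(\cQ)$. By Proposition \ref{prop:rational} and Lemma \ref{lem:acyclic}, the map $\gamma_{A,D}$ is bijective whenever $D$ is separable and $\cQ$-stable and satisfies the UCT.

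For (1), choose a homomorphism $K_0(A) \to \Q$ sending $[1]$ to $1$. Lift it to $KK(A, \cO_\infty \otimes \cQ)$ and apply Theorem \ref{thm:Kirchberg}(1).

For (2), choose $\kappa \in KK(A_0, A)$ as in the proof of Lemma \ref{lem:acyclic}. There is $r \in KK(A, A_0 \otimes \cQ)$ such that $r \circ \kappa$ is the class of the inclusion $A_0 \to A_0 \otimes \cQ$. Hence $\kappa \otimes \id_B$ induces an injection
\[ K_*(A_0 \otimes B) \otimes \Q \to K_*(A \otimes B) \otimes \Q. \]
The assertion follows from the K\"unneth formula for $A_0$.

For (3), recall that a strongly self-absorbing algebra absorbs each of its unital strongly self-absorbing subalgebras \cite{TW}. If $[1]$ has infinite order in $K_0(A)$, then (1) gives $A \otimes \cO_\infty \otimes \cQ \cong \cO_\infty \otimes \cQ$. Otherwise the unit of the Kirchberg algebra $A \otimes \cO_\infty \otimes \cQ$ has class zero, so this algebra contains $\cO_2$ unitally and absorbs it. In both cases $A \otimes \cQ$ satisfies the UCT. The conclusion follows from the classification of strongly self-absorbing algebras in the UCT class \cite[Corollary 6.7]{TWW}.
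\end{proof}

\begin{remark}
Theorem A compares two statements about all separable nuclear algebras. Its proof applies each of them to auxiliary algebras, so it is not a criterion for the embeddability of an individual algebra. We do not know whether these statements imply that $A \otimes \cQ$ satisfies the UCT, with arbitrary coefficients, for every separable nuclear $A$.
\end{remark}

\end{document}
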